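# The Sensitivity of Approximate Maximum Matching Is Θ(log Δ / ε²)

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sensitivity of a randomized matching algorithm is the expected number of output edges that change when one input edge is deleted. We determine the optimal sensitivity of a $(1-\varepsilon)$-approximation on graphs of maximum degree $\Delta$: it is $\Theta(\varepsilon^{-2}\log\Delta)$. The best previous upper bounds were $\Delta^{O(1/\varepsilon)}$ and $\sqrt n\,(\varepsilon^{-1}\log n)^{O(1/\varepsilon)}$, and the best lower bound was $\Omega(1/\varepsilon)$. Our algorithm is one maximum weight matching computation with random weights. It builds on the stability of vertex-perturbed matchings, which Behnezhad recently used for stochastic matching. We also give a $(1-\varepsilon)$-approximation for weighted matching whose normalized sensitivity and Lipschitz constant are $\mathrm{poly}(1/\varepsilon)\log\Delta$. This answers a question of Yoshida and Zhou.

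## 1. Introduction

Graphs are finite and simple. We write $\mu(G)$ for the maximum size of a matching and $\mu_w(G)$ for the maximum weight. A randomized algorithm $A$ is a *$(1-\varepsilon)$-approximation* if it always outputs a matching and $\mathbb E|A(G)|\ge(1-\varepsilon)\mu(G)$, and similarly with weights. Algorithms are given $\varepsilon$ and a degree bound $\Delta$. One may always take $\Delta=n$, the number of vertices.

The *sensitivity* of $A$ [VY23, YZ21] is

$$\sup_{G,\;e\in E(G)}\ \min_{\text{couplings}}\ \mathbb E\,|A(G)\,\triangle\,A(G-e)|.$$

### Previous results

Exact algorithms have sensitivity $\Omega(n)$ [VY23]. Random greedy is a $1/2$-approximation with sensitivity $O(1)$ [CHK16, VY23]. For $(1-\varepsilon)$-approximation, the following was known.

* Varma and Yoshida [VY23] obtained a slightly sublinear bound, $n^{1/(1+\Omega(\varepsilon^2))}$ for fixed $\varepsilon$, when the deleted edge is random.
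* Yoshida and Zhou [YZ21] claimed a bound depending only on $\varepsilon$. Yoshida and Zhang [YZ25] found a flaw in the proof.
* Yoshida and Zhang [YZ25] proved the best upper bounds known to us: $\Delta^{O(1/\varepsilon)}$, and $\sqrt n\,(\varepsilon^{-1}\log n)^{O(1/\varepsilon)}$ for unrestricted degree.
* For randomized algorithms, the best lower bound known to us is the $\Omega(1/\varepsilon)$ given by even cycles; see [YZ21].

Two weighted versions have been studied.

* The *normalized weighted sensitivity* [YZ21] is at most $K$ if, for all $G$ and $e$, some coupling has $\mathbb E\,w(A(G)\triangle A(G-e))\le Kw_e$.
* The *Lipschitz constant* [KY23] is at most $K$ if, for all weight vectors $w,w'\ge0$ on one graph, the outputs $M,M'$ can be coupled so that $\mathbb E\|w\mathbf 1_M-w'\mathbf 1_{M'}\|_1\le K\|w-w'\|_1$. Products here are coordinatewise.

These two papers achieve approximation ratios approaching $1/8$. Yoshida and Zhou [YZ21, Section 6] ask whether ratio $1-\varepsilon$ is possible with low normalized weighted sensitivity.

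### New results

**Theorem 1 (upper bound).** For every $\varepsilon\in(0,1)$ and $\Delta\ge2$ there is a polynomial-time $(1-\varepsilon)$-approximation $A$ with the following property. If $G,G'$ have maximum degree at most $\Delta$ and differ only in edges at one vertex, then running $A$ on both with the same random seed gives

$$\mathbb E|A(G)\triangle A(G')|=O(\varepsilon^{-2}\log\Delta).$$

This covers both edge and vertex deletions, in graphs that need not be bipartite.

**Theorem 2 (lower bound).** There is an absolute constant $\varepsilon_0>0$ such that, for all $\varepsilon\le\varepsilon_0$ and $\Delta\ge3$, every $(1-\varepsilon)$-approximation on bipartite graphs of maximum degree at most $\Delta$ has sensitivity $\Omega(\varepsilon^{-2}\log\Delta)$. On $n$-vertex graphs, the sensitivity is $\Omega(\varepsilon^{-1}\sqrt{\log n})$ whenever $\varepsilon^2\log n$ exceeds an absolute constant.

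Theorem 2 makes no assumption on running time. The bound claimed in [YZ21] is therefore unattainable; Section 3.5 treats their exact formulation.

**Theorem 3 (weights).** For arbitrary nonnegative weights and $\Delta\geq 2$, there is a polynomial-time $(1-\varepsilon)$-approximation whose normalized weighted sensitivity and Lipschitz constant are both $O(\varepsilon^{-20}\log\Delta)$. For $\varepsilon\le\varepsilon_0$ and $\Delta\ge3$, each of these quantities is $\Omega(\varepsilon^{-2}\log\Delta)$ for every $(1-\varepsilon)$-approximation.

We allow arithmetic on, and sampling of, real numbers. For Theorem 1, $O(\log(n/\varepsilon))$ bits per number suffice.

### Ideas

Behnezhad [Beh26] gives vertices independent random weights and takes an optimal matching. The key fact is that a change at one vertex alters the *covered set* in at most two vertices, whatever the degrees. He uses this to bound the total covariance of the coverage indicators. Related stability facts appear in [KR24] and, for Gibbs distributions, in [YZ25].

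This fact does not by itself control the *edges*, since the two vertices may be the ends of a long alternating path. We choose the random weights so that, for each fixed vertex, being in the interior of that path is at most $O(\varepsilon^{-2}\log\Delta)$ times as likely as being one of its ends. There are only two ends, so summing over vertices bounds the expected length. The comparison uses the memorylessness of exponential shifts, as in [MPX13].

For the lower bound, we place sources and sinks in a network according to a Gaussian field. A good matching must send flow downhill in this field. Each source or sink carries very little information about the slope of any edge. Gaussian integration by parts then shows that it must influence many edges.

## 2. The upper bound

We prove a version with bounded weights, which Section 4 also uses. Theorem 1 is the case $W=1$.

Suppose all weights lie in $[1/W,1]$. Put

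$$H=\sum_{i=1}^{2\Delta}\frac1i,\qquad p=\frac{\varepsilon}{4W},\qquad \eta=\frac{\varepsilon}{4WH}.$$

**Algorithm.** Draw the following independently.

* For each vertex $u$, a *reserve* $r_u$. It is $0$ with probability $1-p$, and otherwise exponential with mean $1$.
* For each potential edge $e$, an exponential variable $\xi_e$ with mean $\eta$.

Output the matching $M$ that maximizes

$$\operatorname{score}(M)=\sum_{e\in M}(w_e+\xi_e)+\sum_{u\notin V(M)}r_u .$$

The maximizer is almost surely unique, and we ignore null events throughout. It is a maximum weight matching for the weights $w_{uv}+\xi_{uv}-r_u-r_v$, so it can be found in polynomial time [Edm65].

**Proposition 4.** The output satisfies $\mathbb E\,w(M)\ge(1-\varepsilon)\mu_w(G)$. If $G,G'$ have maximum degree at most $\Delta$ and differ only in edges at one vertex $v$, then their outputs under the same seed satisfy

$$\mathbb E|M\triangle M'|\le 1+160\,W^2H/\varepsilon^2 .$$

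### 2.1 Approximation

Let $M^*$ be a maximum weight matching. It is maximal, so $V(M^*)$ is a vertex cover. Also $|M^*|\le W\mu_w(G)$. Since $\operatorname{score}(M)\ge\operatorname{score}(M^*)$,

$$w(M^*)-w(M)\le\sum_{u\in V(M^*)}r_u+\sum_{e\in M}\xi_e\le\sum_{u\in V(M^*)}\Big(r_u+\max_{e\in E(G):\,u\in e}\xi_e\Big).$$

The maximum of at most $2\Delta$ of the variables $\xi_e$ has mean at most $\eta H$. So the expected loss is at most $2|M^*|(p+\eta H)\le\varepsilon\mu_w(G)$.

### 2.2 Sensitivity

Say that a vertex *flips* if exactly one of $M,M'$ covers it. Say that it *switches* if both cover it, by different edges. Counting degrees in $M\triangle M'$ gives

$$|M\triangle M'|=\#\text{switches}+\tfrac12\,\#\text{flips}.\tag{1}$$

The first lemma is the stability lemma of [Beh26], with edge weights added.

**Lemma 5.** At most two vertices flip.

*Proof.* Suppose a path or cycle component $K$ of $M\triangle M'$ avoids $v$. Its edges lie in both graphs. So $M\triangle K$ is a matching of $G$, and $M'\triangle K$ is a matching of $G'$. These two exchanges alter the scores by opposite amounts, which contradicts the uniqueness of the optima. Hence $M\triangle M'$ is empty, a single path, or a single cycle. Only the ends of a path flip. ∎

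**Lemma 6.** For every vertex $u$,

$$\Pr[u\text{ switches}]\le\frac5{p\eta}\,\Pr[u\text{ flips}].$$

*Proof.* Let $J$ be the set of edges at $u$ in $G\cup G'$, so $|J|\le2\Delta$. Condition on all variables except $r_u$ and $(\xi_e)_{e\in J}$. We prove the inequality under this conditioning.

**The choice at $u$.** Write $\mathrm{OPT}$ for the optimal score of a graph. For $e=ux\in J$, put

$$a_e=w_e+\mathrm{OPT}(G-u-x)-\mathrm{OPT}(G-u)$$

if $e\in G$, and $a_e=-\infty$ otherwise. Define $a'_e$ from $G'$ in the same way. These numbers are fixed by the conditioning. They are at most $1$, because $r_x\ge0$.

In $G$, the best score of a matching that uses $e$ is $\mathrm{OPT}(G-u)+a_e+\xi_e$. The best score of a matching that leaves $u$ uncovered is $\mathrm{OPT}(G-u)+r_u$. So $u$ takes the edge with the largest *offer* $a_e+\xi_e$ if that offer exceeds $r_u$, and is otherwise uncovered. The same holds in $G'$ with the offers $a'_e+\xi_e$.

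Define

$$c_e=\max(a_e,a'_e),\qquad \delta_e=|a_e-a'_e|\in[0,\infty],\qquad X_e=c_e+\xi_e,$$

$$B_e=\max\Big\{0,\ c_e,\ \max_{f\in J\setminus\{e\}}X_f\Big\}.$$

The two offers of $e$ are $X_e$ and $X_e-\delta_e$. Consider the events

$$\mathcal S_e=\{B_e<X_e<B_e+\delta_e\},\qquad \mathcal F_e=\{\max(B_e,X_e-\delta_e)<r_u<X_e\}.$$

**A switch implies some $\mathcal S_e$.** Suppose $u$ switches, and let $e$ maximize $X_e$. Since $u$ is covered, $X_e>0$, and hence $X_e>B_e$. If $X_e-\delta_e>B_e$, then $e$ makes the best offer in both graphs, and $u$ cannot switch. So $\mathcal S_e$ holds.

**The events $\mathcal F_e$ are disjoint, and each implies a flip.** On $\mathcal F_e$, the edge $e$ is the unique maximizer of $X_e$, which gives disjointness. In one graph its offer exceeds $r_u$. In the other graph every offer is below $r_u$.

It remains to show that $\Pr[\mathcal F_e]\ge(p\eta/5)\Pr[\mathcal S_e]$.

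**Comparing the two events.** The variable $B_e$ is independent of $(\xi_e,r_u)$. Given $B_e$, the event $X_e>B_e$ has probability $q(B_e)=\exp(-(B_e-c_e)/\eta)$. On that event, the overshoot $Y=X_e-B_e$ is exponential with mean $\eta$. Therefore

$$\Pr[\mathcal S_e]=\mathbb E[q(B_e)]\,\big(1-\exp(-\delta_e/\eta)\big).$$

When $X_e>B_e$, the event $\mathcal F_e$ asks that $r_u$ lie in a subinterval of $(0,B_e+Y)$ of length $\min(\delta_e,Y)$. The density of $r_u$ there is at least $p\exp(-B_e-Y)$. So

$$\Pr[\mathcal F_e]\ge p\;\mathbb E[q(B_e)\exp(-B_e)]\;\mathbb E[\exp(-Y)\min(\delta_e,Y)].$$

Two decreasing functions of one random variable have nonnegative covariance. Also $\mathbb EB_e\le1+\eta H\le5/4$. With Jensen's inequality, these facts give

$$\mathbb E[q(B_e)\exp(-B_e)]\ge\mathbb E[q(B_e)]\exp(-5/4).$$

For the last factor,

$$\mathbb E[\exp(-Y)\min(\delta_e,Y)]=\int_0^{\delta_e}\frac{\exp(-s(1+1/\eta))}{1+\eta}\,ds\ge\frac{\eta}{(1+\eta)^2}\big(1-\exp(-\delta_e/\eta)\big).$$

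Since $\eta\le1/6$, we have $(1+\eta)^2\exp(5/4)<5$, and the lemma follows. ∎

Sum Lemma 6 over $u$, and apply Lemma 5 and (1). This gives $\mathbb E|M\triangle M'|\le1+10/(p\eta)$, which proves Proposition 4 and Theorem 1. ∎

*Precision.* We use the isolation argument of [MVV87]. If the two best scores are within $\zeta$ of each other, then some $\xi_e$ is within $\zeta$ of the threshold at which $e$ enters the optimum. This has probability at most $2|E|\zeta/\eta$. So for $W=1$, using $O(\log(n/\varepsilon))$ bits per variable changes the output with probability at most $\varepsilon/n^2$. This affects only the constants in Theorem 1.

## 3. The lower bound

Fix an integer $\ell\ge4$ and an even integer $t\ge2$. Put $b=\ell^2$ and $k=t^2$. We will prove a lower bound of $\Omega(\ell t^2)$, and then take $\ell=\Theta(\log\Delta)$ and $t=\Theta(1/\varepsilon)$.

### 3.1 A network with a Gaussian field

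**Lemma 7.** There is a graph $\Lambda$ on $\{\pm1\}^b$ with the following properties.

1. Its maximum degree is at most $2^{\ell-4}$, and adjacent vertices differ in exactly $\ell$ coordinates.
2. For every $\sigma\in\{\pm1\}^b$, it has a matching $Q(\sigma)$ with at least $2^b/32$ edges. Each edge of $Q(\sigma)$ can be oriented $y\to y'$ so that $y$ agrees with $\sigma$ wherever $y$ and $y'$ differ.

*Proof.* Split the coordinates into $\ell$ groups of size $\ell$. Let $D=2^{\ell-4}$. Choose sets $I_1,\dots,I_D$ independently, each containing one uniformly random coordinate from each group. For every $j$, join each $y$ to the vector obtained by negating its coordinates in $I_j$. Coordinatewise multiplication by $\sigma$ is an automorphism, so it suffices to treat $\sigma=(1,\dots,1)$.

A *candidate* is an index $j$ together with an $I_j$-edge whose ends are constant on $I_j$. There are $D2^{b-\ell}=2^b/16$ candidates, and candidates with the same index are disjoint.

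For $i\ne j$, the fraction of vectors that are constant on both $I_i$ and $I_j$ is at most $4\cdot2^{-2\ell+|I_i\cap I_j|}$. Moreover $\mathbb E\,2^{|I_i\cap I_j|}=(1+1/\ell)^\ell<3$. So the expected number of intersecting pairs of candidates is at most

$$\tfrac12D^2\cdot12\cdot2^{b-2\ell}<2^b/32.$$

Fix a choice that meets this bound, and discard one candidate from each intersecting pair. ∎

There is an absolute constant $h>0$ such that, for every even $k\ge4$, some 3-regular graph $X$ on $[k]$ has at least $h|U|$ edges leaving each set $U$ with $|U|\le k/2$ [Bol88]. The max-flow min-cut theorem then gives the following fact.

> **Routing fact.** Any demands on $[k]$ that sum to zero and have absolute value at most $K$ can be routed in $X$ with flow at most $K/h$ on each edge.

Let $\mathcal Y=(\{\pm1\}^b)^k$. The *network* has node set $Z=\mathcal Y\times[k]$ and two kinds of edges.

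* Each *cloud* $\{y\}\times[k]$ carries a copy of $X$.
* Nodes $(y,j)$ and $(y',j)$ are adjacent if $y,y'$ agree outside block $j$ and their $j$-th blocks are adjacent in $\Lambda$.

Its maximum degree is at most $2^{\ell-4}+3$. The nodes $(y,j)$ with $j\le t$ are *terminals*. There are $T=t|\mathcal Y|$ terminals and $N=|Z|=tT$ nodes.

Let $g$ be a standard Gaussian vector in $\mathbb R^{bk}$. Define the field

$$f(y,j)=f(y)=\frac{\langle g,y\rangle}{\ell t}.$$

Each $f(y)$ is standard normal. Adjacent nodes have $y$-parts that differ in at most $\ell$ coordinates. So for every node $u$ and every network edge $zz'$,

$$\big|\operatorname{Cov}\big(f(u),\,f(z)-f(z')\big)\big|\le\kappa:=\frac2{\ell t^2}.\tag{2}$$

### 3.2 Many disjoint downhill paths

Put $\gamma=1/256$. Given a threshold $\tau$, call a terminal *high* if $f\ge\tau+2\gamma$ there, and *low* if $f\le\tau-2\gamma$. Let $R$ be the maximum number of node-disjoint paths from high terminals to low terminals.

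**Lemma 8.** There is an absolute constant $c\in(0,1)$ such that $\mathbb ER\ge cT$ for some deterministic $\tau$.

*Proof.* **A downhill digraph.** Given $g$, form a digraph on $\mathcal Y$ as follows. Put an arc $y\to y'$ of colour $j$ if $y,y'$ agree outside block $j$ and their $j$-th blocks form an oriented edge of $Q(\sigma_j)$. Here $\sigma_j$ is the sign vector of the $j$-th block of $g$. There are at least $k|\mathcal Y|/32$ arcs.

The *drop* of an arc or path is the value of $f$ at its start minus the value at its end. An arc that negates the coordinate set $I$ has drop $2\sum_{i\in I}|g_i|/(\ell t)>0$. So the digraph is acyclic. Given the signs of $g$, each arc has expected drop $2\sqrt{2/\pi}/t\ge1/t$. Hence the expected total drop of all arcs is at least $T/32$.

Let $d(y)$ be the outdegree of $y$ minus its indegree. For fixed $g$ and uniform $y$, this is a sum of $k$ independent mean-zero variables with values in $\{0,\pm1\}$. Thus $\mathbb E_y\,d(y)^2\le t^2$.

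Decompose the arcs into directed paths so that $\max(d(y),0)$ paths start at $y$ and $\max(-d(y),0)$ paths end there. The number of paths is $\frac12\sum_y|d(y)|\le T/2$. Their total drop equals that of the arcs.

**Discarding atypical ends.** Let $L=5\cdot64^2$. Call $y$ *bad* if $|d(y)|>Lt$ or $|f(y)|>L$. For random $g$ and uniform $y$, this has probability at most $2/L^2$. Call a path bad if it has a bad end, and good otherwise. By Cauchy–Schwarz and $\mathbb Ef(y)^4=3$,

$$\mathbb E[\#\text{bad paths}]\le\mathbb E\sum_{y\text{ bad}}|d(y)|\le\frac{\sqrt2\,T}{L},$$

$$\mathbb E\sum_{\text{paths}}\text{drop}^2\le2\,\mathbb E\sum_y|d(y)|f(y)^2\le2\sqrt3\,T.$$

By Cauchy–Schwarz again, the bad paths have expected total drop at most $T\sqrt{2\sqrt6/L}\le T/64$. So the good paths have expected total drop at least $T/64$.

**Choosing $\tau$.** Draw $\tau$ uniformly from $[-L,L]$. *Select* a good path if it starts where $f\ge\tau+2\gamma$ and ends where $f\le\tau-2\gamma$. A good path is selected with probability at least $(\text{drop}-4\gamma)/(2L)$. So the number $P$ of selected paths satisfies

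$$\mathbb EP\ge\frac{T/64-2\gamma T}{2L}=\frac T{256L}.$$

Fix a value of $\tau$ for which this bound holds.

**Lifting to the network.** For each arc $y\to y'$ of colour $j$ on a selected path, send one unit of flow from $(y,j)$ to $(y',j)$. Each node meets at most one such arc, because $Q(\sigma_j)$ is a matching.

If $s$ selected paths start at $y$, inject $s/t\le L$ units at each terminal of its cloud. Extract flow in the same way where selected paths end.

Within each cloud, the resulting imbalances sum to zero and have absolute value at most $L+1$. Cancel them using the routing fact. This gives a flow of value $P$ from high terminals to low terminals, with at most $C=(L+1)(1+3/h)$ units passing through each node.

Divide the flow by $C$. Integrality of maximum flow with unit node capacities gives $R\ge P/C$. Take $c=1/(256LC)$. ∎

### 3.3 The hard distribution

For each node $z$, create two vertices $z^{\rm in}$ and $z^{\rm out}$. The *core edges* are always present. They are $z^{\rm out}z^{\rm in}$ for each node $z$, and $z^{\rm out}z'^{\,\rm in}$ for each ordered pair $(z,z')$ of adjacent nodes.

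Each terminal $z$ also has two *optional edges*, each leading to its own new leaf. These are a *source edge* at $z^{\rm in}$ and a *sink edge* at $z^{\rm out}$. Let $\rho(x)=\min(1,\max(0,x))$. Given $g$, include the optional edges independently, with probabilities

$$\rho\Big(\frac{f(z)-\tau}\gamma-1\Big)\ \text{ for the source edge},\qquad \rho\Big(\frac{\tau-f(z)}\gamma-1\Big)\ \text{ for the sink edge}.$$

The resulting graph $G$ is bipartite and has at most $4N$ vertices. Its maximum degree is at most $2^{\ell-4}+5$, even with all optional edges present.

Every high terminal has its source edge, and every low terminal has its sink edge. Start from the matching $\{z^{\rm out}z^{\rm in}:z\in Z\}$. Disjoint high-to-low paths in the network give disjoint augmenting paths for this matching. Hence

$$\mu(G)\ge N+R.\tag{3}$$

Let $\varphi(z)$ be $(f(z)-\tau)/\gamma$ clipped to $[-1,1]$. For a core edge $e=z^{\rm out}z'^{\,\rm in}$, put $\nabla_e=\varphi(z)-\varphi(z')$. We claim that every matching $M$ of $G$ satisfies

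$$\sum_{\text{core }e\in M}\nabla_e\ge2(|M|-N).\tag{4}$$

To see this, give charge $1-\varphi(z)$ to $z^{\rm out}$, charge $1+\varphi(z)$ to $z^{\rm in}$, and charge $0$ to each leaf. The charges are nonnegative and sum to $2N$. The ends of a present optional edge have total charge $2$. The ends of a core edge $e$ have total charge $2-\nabla_e$. Summing over $M$ proves (4).

Now let $A$ be a $(1-\varepsilon)$-approximation with sensitivity $S$, where $\varepsilon t\le c/4$. Put $x_e(g)=\Pr[e\in A(G)\mid g]$. By (3), (4) and Lemma 8,

$$\sum_{\text{core }e}\mathbb E[\nabla_e\,x_e]\ge2\big((1-\varepsilon)cT-\varepsilon tT\big)\ge\frac{cT}2.\tag{5}$$

### 3.4 Integration by parts

**Lemma 9.** $\displaystyle\sum_{\text{core }e}\mathbb E[\nabla_e\,x_e]\le\frac{2\kappa TS}{\gamma^2}$.

*Proof.* Let $\pi_o(g)$ be the inclusion probability of the optional edge $o$. Then $x_e(g)=F_e(\pi(g))$ for a multilinear polynomial $F_e$. The derivative $\partial_oF_e$ is an average, over the other optional edges, of

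$$\Pr[e\in A(G+o)]-\Pr[e\in A(G-o)].$$

The $\ell_1$ distance between two vectors of edge marginals is at most the expected Hamming distance under any coupling. So for every $o$ and every vector $\pi$ of inclusion probabilities,

$$\sum_e|\partial_oF_e(\pi)|\le S.\tag{6}$$

Fix a core edge $e=z^{\rm out}z'^{\,\rm in}$. We may assume that $z,z'$ lie in different clouds, since otherwise $\nabla_e=0$. Write

$$U=f(z)-f(z')=\langle a,g\rangle,\qquad v=\|a\|_2^2,\qquad g=g^\perp+Ua/v.$$

Then $U$ is centred normal with variance $v$ and is independent of $g^\perp$. Condition on $g^\perp$.

The sum $f(z)+f(z')$ is uncorrelated with $U$, so it is now fixed. Replacing $U$ by $-U$ therefore exchanges $f(z)$ and $f(z')$. It follows that $\nabla_e=\psi(U)$ for an odd function $\psi$ with $|\psi(s)|\le|s|/\gamma$.

Let $\phi_v$ be the density of $U$, and put $K(s)=\int_s^\infty\psi(r)\phi_v(r)\,dr$. Since $\psi$ is odd, $K$ is even, and

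$$|K(s)|\le\frac1\gamma\int_{|s|}^\infty r\,\phi_v(r)\,dr=\frac v\gamma\,\phi_v(s).$$

As a function of $U$, the quantity $x_e$ is bounded and Lipschitz. Integrating by parts,

$$\mathbb E[\nabla_e\,x_e\mid g^\perp]=\int K(s)\,\frac{\partial x_e}{\partial U}(s)\,ds\le\frac v\gamma\,\mathbb E\Big[\Big|\frac{\partial x_e}{\partial U}\Big|\ \Big|\ g^\perp\Big].$$

For every node $u$, inequality (2) gives $|\partial f(u)/\partial U|=|\operatorname{Cov}(f(u),U)|/v\le\kappa/v$. Each $\pi_o$ is a $(1/\gamma)$-Lipschitz function of a single value $f(u)$. So, almost everywhere,

$$\Big|\frac{\partial x_e}{\partial U}\Big|\le\frac\kappa{\gamma v}\sum_o|\partial_oF_e(\pi(g))|.$$

Averaging over $g^\perp$ gives

$$\mathbb E[\nabla_e\,x_e]\le\frac\kappa{\gamma^2}\,\mathbb E\sum_o|\partial_oF_e(\pi(g))|.$$

Sum over $e$, and apply (6) to each of the $2T$ optional edges. ∎

**Proof of Theorem 2.** Combining (5) with Lemma 9,

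$$S\ge\frac{c\gamma^2}{4\kappa}=\frac{c\gamma^2}8\,\ell t^2.$$

Let $t$ be the largest even integer at most $c/(4\varepsilon)$. For sufficiently small $\varepsilon$, we have $t\ge2$ and $t=\Theta(1/\varepsilon)$.

*The case $\Delta\ge6$.* Take $\ell=\max(4,\lfloor\log_2\Delta\rfloor)$. Then $2^{\ell-4}+5\le\Delta$, and $S=\Omega(\varepsilon^{-2}\log\Delta)$.

*The case $3\le\Delta\le5$.* Take the instances with $\ell=4$. They have $n\le4N\le4\mu(G)$ vertices and at most six potential edges at each vertex. Replace each vertex by a path on 11 vertices, and attach its potential edges to fixed, distinct odd positions. The new graph is bipartite and has maximum degree at most 3.

If a matching uses $j$ original edges at such a path, then the path holds at most $\min(5,6-j)$ further matching edges. It can hold five when $j\le1$. So the new matching number is $\mu(G)+5n\le21\mu(G)$.

Given a matching $\widetilde M$ of the new graph, let each original vertex nominate its first original edge in $\widetilde M$. Keep the edges nominated by both ends. This gives a matching of $G$ of size at least $|\widetilde M|-5n$. Inserting or deleting one edge of $\widetilde M$ changes at most three kept edges.

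Thus a $(1-\varepsilon)$-approximation for degree 3 with sensitivity $S$ yields a $(1-21\varepsilon)$-approximation on the original instances with sensitivity at most $3S$. Choosing $t$ for $21\varepsilon$ in place of $\varepsilon$ gives $S=\Omega(\varepsilon^{-2})$.

*The bound in terms of $n$.* Take the largest $\ell$ with $4t^22^{\ell^2t^2}\le n$, and pad with isolated vertices. If $\varepsilon^2\log n$ is large enough, then $\ell\ge4$ and $\ell=\Omega(\sqrt{\log n}/t)$. So $S=\Omega(\varepsilon^{-1}\sqrt{\log n})$. ∎

### 3.5 Algorithms that succeed with constant probability

The claim in [YZ21] requires $|A(G)|\ge(1-\varepsilon)\mu(G)$ only with probability $0.99$. We show that even probability $1/2$ forces $S+1=\Omega(\varepsilon^{-1}\log\Delta)$, for small $\varepsilon$ and $\Delta\ge6$.

Reweight the law of $M=A(G)$ by

$$\chi=\rho\Big(\frac{|M|/\mu(G)-1+2\varepsilon}{\varepsilon}\Big).$$

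We have $\mathbb E\chi\ge1/2$. The reweighted law is a $(1-2\varepsilon)$-approximation, with marginal vector $x=\mathbb E[\chi\mathbf 1_M]/\mathbb E\chi$.

Let primes refer to $G-o$. The two matching numbers differ by at most one, so $\mu(G)\,|\chi-\chi'|\le(|M\triangle M'|+1)/\varepsilon$. Under an optimal coupling of $M$ and $M'$,

$$\|x-x'\|_1\le2\,\mathbb E\|\chi\mathbf 1_M-\chi'\mathbf 1_{M'}\|_1+2\mu(G)\,\mathbb E|\chi-\chi'|\le2S+\frac{4(S+1)}\varepsilon.$$

For $\Delta\ge6$, the proof of Theorem 2 uses sensitivity only through the bound (6) on marginals. Hence $2S+4(S+1)/\varepsilon=\Omega(\varepsilon^{-2}\log\Delta)$, as required.

## 4. Arbitrary weights

The lower bounds in Theorem 3 follow from Theorem 2. For normalized sensitivity, use unit weights. For the Lipschitz constant, give absent optional edges weight $0$ and all other edges weight $1$, and discard zero-weight edges from the output.

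For the upper bound, we combine Proposition 4 with the overlapping weight windows of Bernstein, Chen, Dudeja, Langley, Sidford and Tu [BCD+25]. It suffices to obtain ratio $1-O(\varepsilon)$ for $\varepsilon\le1/2$. Treat edges of weight zero as absent. Put $B=1/\varepsilon$, and for $i\in\mathbb Z$ define

$$C_i=\{e:B^{3i}\le w_e<B^{3i+3}\},\qquad P_i=\{e:B^{3i-1}\le w_e<B^{3i+4}\}.$$

The classes $C_i$ partition the edges. Each edge lies in at most two *windows* $P_i$.

**Algorithm.** The steps use independent randomness.

1. For each window $P_i$, scale its weights by $B^{-3i-4}$ and apply Proposition 4 with $W=B^5$. Call the result $M_i$.
2. Discard an edge from $M_i$ if it touches an edge of some $M_j$ from Step 1 with $j>i$ and $j\equiv i\pmod2$. The remaining edges of each parity form a matching. Let $F$ be the union of these two matchings, so $F$ has maximum degree at most 2.
3. Delete each edge of $F$ independently with probability $\varepsilon$. Multiply the remaining weights by independent uniform variables in $[1,1+\varepsilon]$. Output a maximum weight matching for these weights.

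### 4.1 Approximation

Write $\mu_w=\mu_w(G)$. Let $\nu_i$ be the maximum size of a matching among edges of weight at least $B^{3i+4}$. We first show that

$$\sum_i\mu_w(P_i)\le8\mu_w,\qquad\sum_iB^{3i+3}\nu_i\le4\varepsilon\mu_w.\tag{7}$$

Let $\Gamma$ be the greedy matching in order of decreasing weight. Every edge of $G$ shares a vertex with an edge of $\Gamma$ that is at least as heavy. We also use the geometric-series bound

$$\sum_{i:\,B^{3i+4}\le x}B^{3i+4}\le2x.\tag{8}$$

Charge each edge of an optimal matching of $P_i$ to such a shared vertex. An end of $e\in\Gamma$ receives at most one charge per window. It receives at most $2w_e$ from the windows containing $e$, at most $2w_e$ from lower windows by (8), and nothing from higher windows. This proves the first bound in (7). The second follows from (8) and $\nu_i\le2|\{e\in\Gamma:w_e\ge B^{3i+4}\}|$.

The next lemma is a version of the matching composition lemma of [BCD+25]. We need additive deficits, so we include a proof.

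**Lemma 10.** For any matchings $M_i\subseteq P_i$, with deficits $D_i=\mu_w(P_i)-w(M_i)$,

$$\mu_w\Big(\bigcup_iM_i\Big)\ge(1-24\varepsilon)\mu_w-\sum_iD_i.$$

*Proof.* Start with an optimal matching $M$. For each $i$ in turn, we modify $M$ so that $M\cap C_i\subseteq M_i$, adding only edges of $M_i$. At the end, $M\subseteq\bigcup_iM_i$.

Call a vertex *blocked* if $M$ covers it by an edge of weight at least $B^{3i+4}$. There are at most $2\nu_i$ blocked vertices. In $(M\cap P_i)\triangle M_i$, a blocked vertex can occur only as the end of a path.

From each blocked end, walk to the first edge of $M\cap C_i$ on its path, if there is one. Delete all these edges from $M$. This costs at most $2\nu_iB^{3i+3}$.

Let $K$ be the union of those components of the new symmetric difference that contain an edge of $M\cap C_i$. It contains no blocked vertex. Replace $M$ by $M\triangle K$. This costs at most $D_i$, because $M_i\triangle K$ is a matching in $P_i$.

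The added edges can conflict with other edges of $M$ only at the ends of paths, and only with edges of weight below $B^{3i-1}$. Delete those light edges. There are at most two for each component of $K$, and each component contained an edge of the old matching $M\cap C_i$, of weight at least $B^{3i}$. So this costs at most $2\varepsilon\mu_w(P_i)$.

Sum the three costs over $i$ and apply (7). ∎

By Proposition 4 and (7), $\mathbb E\sum_iD_i\le8\varepsilon\mu_w$.

In Step 2, an edge $e\in M_j$ eliminates at most two edges from each lower window of the same parity. Each such window has $B^{3i+4}\le\varepsilon w_e$. By (8),

$$\text{the edges eliminated by }e\text{ have total weight at most }4\varepsilon w_e.\tag{9}$$

By (7), Step 2 therefore loses at most $32\varepsilon\mu_w$. Step 3 retains at least a fraction $(1-\varepsilon)/(1+\varepsilon)$ of $\mu_w(F)$ in expectation. The overall ratio is $1-O(\varepsilon)$.

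### 4.2 Normalized weighted sensitivity

Delete an edge $f$ from $G$ and keep all random choices fixed.

**Step 1.** At most two windows change. In each, Proposition 4 bounds the expected number of changed edges by $O(B^{12}\log\Delta)$. Each changed edge has weight at most $B^5w_f$. So the expected changed weight is $O(B^{17}\log\Delta)\,w_f$.

**Step 2.** An edge of $M_i\cap M_i'$ changes its fate only if it touches a changed edge in a higher window of the same parity. As in (9), this multiplies the changed weight by at most $1+4\varepsilon$.

**Step 3.** We claim that deleting an edge $a$ from a graph of maximum degree at most 2 changes the output of Step 3 by expected weight at most $4w_a/\varepsilon^2$.

Condition on the random deletions, and let $K$ be the surviving graph. The output can change only in the component of $a$ in $K$. That component has at most $2/\varepsilon$ edges in expectation.

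Take an edge $e=uv\ne a$ in this component, and fix all multipliers except that of $e$. The edge $e$ is used exactly when its perturbed weight exceeds

$$\mathrm{OPT}(K-e)-\mathrm{OPT}(K-u-v),$$

where $\mathrm{OPT}$ now denotes the maximum perturbed weight of a matching. Deleting $a$ lowers each term by an amount in $[0,2w_a]$. So this threshold moves by at most $2w_a$.

The perturbed weight of $e$ is uniform on an interval of length $\varepsilon w_e$. Hence $e$ changes with probability at most $2w_a/(\varepsilon w_e)$, and contributes at most $2w_a/\varepsilon$ to the expected changed weight. The edge $a$ itself contributes at most $w_a$. This proves the claim.

Now pass from $F$ to $F'$ one edge at a time, through $F\cap F'$. Every intermediate graph has maximum degree at most 2. So the final output changes by expected weight

$$O(\varepsilon^{-19}\log\Delta)\,w_f.\tag{10}$$

### 4.3 The Lipschitz constant

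We add a random rounding of the weights, in the spirit of [KY23]. Before running the algorithm, replace each positive weight by

$$\widehat w_e=(1+\varepsilon)^{\lfloor\log_{1+\varepsilon}w_e+\theta_e\rfloor},$$

where the $\theta_e$ are independent and uniform in $[0,1]$. Each weight changes by a factor of at most $1+\varepsilon$. So the ratio $1-O(\varepsilon)$ and the bound (10) still hold.

By the triangle inequality, it suffices to compare vectors $w,w'$ that differ on a single edge $f$, with $w_f<w_f'$. Use the same seed for both. The rounded vectors differ with probability at most

$$\min\{1,\ \log_{1+\varepsilon}(w_f'/w_f)\}=O\Big(\frac{w_f'-w_f}{\varepsilon w_f'}\Big).$$

When they agree, so do the outputs. When they differ, compare both outputs with the output on $G-f$. By (10), the conditional expectation of $w'(M\triangle M')$ is then $O(\varepsilon^{-19}\log\Delta)\,w_f'$. Therefore

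$$\mathbb E\|w\mathbf 1_M-w'\mathbf 1_{M'}\|_1\le(w_f'-w_f)+\mathbb E\,w'(M\triangle M')=O(\varepsilon^{-20}\log\Delta)\,(w_f'-w_f).$$

This proves Theorem 3. ∎

## 5. What remains open

Theorems 1 and 2 determine the sensitivity up to a constant factor as a function of $\varepsilon$ and $\Delta$. As a function of $n$, for fixed small $\varepsilon$, they place it between $\Omega(\sqrt{\log n})$ and $O(\log n)$; we do not close this gap. In Theorem 3 the dependence on $\Delta$ is optimal, but we have not optimized the power of $\varepsilon$.
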